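\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
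\newcommand{\cEnd}{\mathcal{E}\mathit{nd}}
\newcommand{\defi}[1]{{\bf\upshape\sffamily #1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\phi}{\varphi}

\title[The BGS rank bound for Ulrich modules]{The Buchweitz--Greuel--Schreyer rank bound\\ for Ulrich modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the rank conjecture of Buchweitz, Greuel and Schreyer for Ulrich modules over every projective hypersurface, in every characteristic. In particular, an Ulrich bundle on a smooth hypersurface of dimension $n$ and degree at least $2$ has rank at least $2^{\lfloor (n-1)/2\rfloor}$. Spinor bundles attain this bound, and in large dimension it is attained only on quadrics. We also show that in each fixed degree, the rank of an arbitrary nonfree graded maximal Cohen--Macaulay module is exponential in the codimension of the singular locus.
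\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The rank conjectures of commutative algebra and topology predict that a free complex with small support has rank at least a power of $2$. Sam, VandeBogert and Weyman \cite{SVW} study these powers of $2$ through Kostant's theorem, by computing the total ranks of a large family of resolutions. Their model is Kostant's $\rho$-decomposition \cite{kostant}, which writes the exterior algebra $\bigwedge^\bullet \fg$, and hence the total Tor of the Koszul complex, as a sum of squares of the representation $L_\rho$. The square root here is the spin module, and the spin module is a matrix factorization of the Killing form. This suggests two questions:
\begin{enumerate}
\item Is the spin module the smallest matrix factorization, in the way that the Koszul complex is the smallest resolution?
\item Can the objects furnished by Kostant's theorem be used to prove \emph{lower} bounds on ranks?
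\end{enumerate}
The first question is a conjecture of Buchweitz, Greuel and Schreyer from 1987. We answer it for linear matrix factorizations, and the proof answers the second.

For resolutions, the bound $2^n$ on the total rank is a theorem of Walker \cite{walker} outside characteristic $2$. For general complexes it holds in characteristic $2$ \cite{vandebogert} and fails otherwise \cite{IW}. Much less is known for matrix factorizations.

\subsection{A Square Root of the Total Rank Bound}

Let $\bk$ be a field, let $S=\bk[x_1,\dots,x_r]$, let $f\in S$ be a form of degree $d\ge 2$, and put $R=S/(f)$. Let $c$ be the codimension in $\Spec R$ of the locus where all partial derivatives of $f$ vanish. We assume $c \ge 2$, so that $R$ is a domain, and we set
\[
e=\left\lfloor \frac{c-2}{2}\right\rfloor .
\]
If $f$ defines a smooth projective hypersurface of dimension $n$, then $c=n+1$ and $e=\lfloor (n-1)/2\rfloor$. The graded case of \cite[Conjecture A]{BGS} reads as follows.

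\begin{conjecture}[Buchweitz--Greuel--Schreyer]\label{conj:BGS}
Every nonfree graded maximal Cohen--Macaulay $R$-module has rank at least $2^e$.
\end{conjecture}

A \defi{linear matrix factorization} of $f$ of size $N\ge 1$ is a pair $(A,B)$ of $N\times N$ matrices of forms with $AB=BA=f\cdot I$, where the entries of $A$ are linear. Up to a shift, the modules $\coker A$ are exactly the nonzero graded \defi{Ulrich modules} over $R$, and $N=d\cdot \rank(\coker A)$. They exist for every $f$ \cite{HUB}. Their least rank is the \defi{Ulrich complexity} of $f$ \cite{BES}.

\begin{theorem}\label{thm:main}
Let $(A,B)$ be a linear matrix factorization of $f$ of size $N$, and let $M=\coker A$. Then:
\begin{enumerate}
\item[\textbf{(Rank)}] $\rank M\ge 2^e$. Thus Conjecture~\ref{conj:BGS} holds for Ulrich modules.
\item[\textbf{(Size)}] $N\ge d\cdot 2^e$.
\item[\textbf{(Rigidity)}] If $d\ge 3$ and $e\ge 9$, then $\rank M>2^e$.
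\end{enumerate}
\end{theorem}

There is no hypothesis on $\bk$ and no genericity hypothesis on $f$. Quadrics show that the bound is sharp for every $e$ (Example~\ref{ex:quadric}). Taking $B=A^{d-1}$ gives a statement about generalized Clifford algebras.

\begin{corollary}
If $A_1,\dots,A_r$ are $N\times N$ matrices over $\bk$, with $N\ge 1$, such that $(x_1A_1+\cdots+x_rA_r)^d=f\cdot I$, then $N\ge d\cdot 2^e$.
\end{corollary}

The earlier bounds that we know for an arbitrary hypersurface are polynomial. Bl\"aser, Eisenbud and Schreyer \cite{BES} bounded the Ulrich complexity from below by a quantity of order $\sqrt c$, and Lopez and Raychaudhury \cite{LR} obtained a bound linear in $n$ for smooth hypersurfaces. Conjecture~\ref{conj:BGS} is known for quadrics, where it is a statement about Clifford algebras. Erman \cite{erman} proved it for generic forms of given degree and strength. Bundles of small rank have been studied through the cohomology of their endomorphism bundles, for instance in \cite{KRR}.

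We do not prove Conjecture~\ref{conj:BGS} for modules that are not Ulrich. For these we obtain an exponential bound whose base depends on the degree.

\begin{theorem}\label{thm:general}
For each $d\ge 2$ there are constants $\beta>1$ and $c_0$, depending only on $d$, with the following property. If $c\ge c_0$, then every nonfree graded maximal Cohen--Macaulay $R$-module has rank at least $\beta^{c}$.
\end{theorem}

Here is the idea behind Theorem~\ref{thm:main}. We may assume that $M$ defines a vector bundle $\cE$ on a smooth hypersurface of odd dimension. The resolution of $\cE$ is pure, with degree sequence $0,1,d,d+1,2d,\dots$. We twist $\cEnd(\cE)$ by a bundle $\cG$ whose cohomology vanishes along this sequence. Then $\cEnd(\cE)\otimes\cG$ has no higher cohomology, and its Euler characteristic is $(\rank \cE)^2$ times an explicit product. It also contains $\cG$, by way of the identity of $\cE$. The number of sections of $\cG$ exceeds the product by a factor of about $4^e$.

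The bundles $\cG$ are the supernatural bundles of Eisenbud and Schreyer, and the idea of matching their roots with the degrees of a pure resolution comes from Boij--S\"oderberg theory \cite{ES,EE}. In characteristic $0$ one can obtain them from the theorem of Bott and Kostant, which also produces the pure resolutions of \cite{EFW} discussed in \cite{SVW}. What we add is their use on the endomorphism bundle, together with the evaluation of the resulting Euler characteristic.

\subsection{Organization}

Part~\ref{part:1} is about polynomials in one variable. There we evaluate a linear functional in closed form and estimate a sequence of rational numbers $R(m,d)$. In Part~\ref{part:2} we identify the functional with an Euler characteristic and show that $R(m,d)$ is a lower bound for the square of the rank. The last section proves Theorem~\ref{thm:general} and does not use Part~\ref{part:1}.

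\part{Combinatorial Aspects}\label{part:1}

\section{A Summation Functional}

\subsection{Setup}

Fix an integer $d\ge 2$. The operator $H(y)\mapsto \sum_{i=0}^{d-1}H(y-i)$ on $\bQ[y]$ preserves degrees and multiplies leading coefficients by $d$, so it is bijective. Define a linear functional $\Lambda\colon \bQ[y]\to\bQ$ by
\begin{equation}\label{eq:Lambda}
\Lambda(h)=H(0),\qquad\text{where}\qquad \sum_{i=0}^{d-1}H(y-i)=h(y).
\end{equation}
Thus $\Lambda(1)=1/d$. Taking $H(y)=h(y)-h(y-1)$ shows that, for every polynomial $h$,
\begin{equation}\label{eq:telescope}
\Lambda\big(h(y)-h(y-d)\big)=h(0)-h(-1).
\end{equation}
For integers $a,b\ge 0$ and $m\ge 1$, put
\[
w_{a,b}(y)=\prod_{j=0}^{a-1}(y+jd)\prod_{j=0}^{b-1}(y+1+jd),\qquad W_m=w_{m,m-1}.
\]
Write $d_0,d_1,d_2,\dots$ for the sequence $0,1,d,d+1,2d,2d+1,\dots$. Then $W_m(y)=\prod_{j=0}^{2m-2}(y+d_j)$.

\subsection{Product formula}

The next identity is a form of Barnes' first lemma. We give a direct proof.

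\begin{proposition}\label{prop:product}
For all $a,b\ge 0$ we have
\[
\Lambda(w_{a,b})=\frac1d\cdot\frac{a!\,b!}{(a+b+1)!}\prod_{j=1}^{a}(jd-1)\prod_{j=1}^{b}(jd+1).
\]
\end{proposition}

\begin{proof}
Let $h=w_{a+1,b+1}$, which vanishes at $0$ and at $-1$. We have
\[
h(y)=w_{a,b}(y)\,(y+ad)(y+1+bd),\qquad h(y-d)=w_{a,b}(y)\,(y-d)(y+1-d).
\]
Hence $h(y)-h(y-d)=d\cdot w_{a,b}(y)\,\ell(y)$, where
\begin{align*}
\ell(y)&=(a+b+2)y+a+1+(ab-1)d\\
&=(a+b+2)(y+ad)-(a+1)\big((a+1)d-1\big)\\
&=(a+b+2)(y+1+bd)-(b+1)\big((b+1)d+1\big).
\end{align*}
By \eqref{eq:telescope}, $\Lambda(w_{a,b}\,\ell)=0$. The last two expressions for $\ell$ therefore give
\begin{align*}
(a+b+2)\,\Lambda(w_{a+1,b})&=(a+1)\big((a+1)d-1\big)\,\Lambda(w_{a,b}),\\
(a+b+2)\,\Lambda(w_{a,b+1})&=(b+1)\big((b+1)d+1\big)\,\Lambda(w_{a,b}).
\end{align*}
The formula follows by induction from $\Lambda(w_{0,0})=1/d$.
\end{proof}

\section{Estimates}

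\subsection{Setup}

For $m\ge 1$ define
\begin{equation}\label{eq:R}
R(m,d)=\frac{\sum_{i=1}^{d-1}W_m(i)}{d^2\,\Lambda(W_m)}
=\frac{(2m)!}{m!\,(m-1)!}\cdot\frac{\sum_{i=1}^{d-1}W_m(i)}{d\,\prod_{j=1}^{m}(jd-1)\prod_{j=1}^{m-1}(jd+1)}.
\end{equation}
The second equality is Proposition~\ref{prop:product}. The aim of this section is the following comparison with $4^{m-1}$.

\begin{proposition}\label{prop:estimate}
\begin{enumerate}[\upshape(1)]
\item $R(m,2)=4^{m-1}$ for all $m\ge 1$.
\item $R(m,d)>(2^{m-1}-1)^2$ for all $m\ge 1$ and $d\ge 2$.
\item $R(m,d)>4^{m-1}$ for all $m\ge 10$ and $d\ge 3$.
\end{enumerate}
\end{proposition}

\begin{example}
We have $R(1,d)=1$ and $R(2,d)=(7d-2)/(2d-1)$. So $R(2,d)<4$ when $d\ge 3$, and the $-1$ in part (2) cannot be dropped. It does no harm, because ranks are integers.
\end{example}

Put $r_m=R(m,d)/4^{m-1}$. Let $\bE_m$ denote the average over $i\in\{1,\dots,d-1\}$ with weights proportional to $W_m(i)$. Since $W_{m+1}(i)=W_m(i)(i+md)(i+1+(m-1)d)$, equation \eqref{eq:R} gives
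\begin{equation}\label{eq:ratio}
\frac{r_{m+1}}{r_m}=\frac{2m+1}{2m}\cdot
\frac{\bE_m\big[(i+md)(i+1+(m-1)d)\big]}{\big((m+1)d-1\big)(md+1)}.
\end{equation}
If $d=2$, then $i=1$ and the right side equals $1$. As $r_1=1$, this proves Proposition~\ref{prop:estimate}(1), and also part (2) for $d=2$. For the rest of the section we assume $d\ge 3$, and we set
\[
\delta=\frac{d-2}{d}\in\left[\tfrac13,1\right).
\]
All decimals in the statements and computations below are exact.

\subsection{The initial term}

\begin{lemma}\label{lem:initial}
We have $r_4\ge 1-\delta/12$, and $\bE_m[i]\ge 1+0.81(d-2)$ for all $m\ge 4$.
\end{lemma}

\begin{proof}
Let $Q=w_{3,3}$. The formulas for sums of powers give the polynomial identities
\begin{align*}
\sum_{i=1}^{d-1}Q(i)&=\frac{4}{105}\,d(d^2-1)(4d^2-1)(53d^2-2),\\
\sum_{i=1}^{d-1}(2i+1)\,Q(i)&=\frac{1}{420}\,d^2(d^2-1)(5501d^4-3193d^2+356).
\end{align*}
Let $\mu$ be the average of $i$ with weights $Q(i)$. Then
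\[
\mu+\frac12=\frac{5501d^5-3193d^3+356d}{6784d^4-1952d^2+64}.
\]
After clearing the denominator, the inequality $\mu\ge 1+0.81(d-2)$ becomes
\[
5.96\,d^5+814.08\,d^4-1611.88\,d^3-234.24\,d^2+304.16\,d+7.68\ge 0 .
\]
This holds for $d\ge 3$, because the second term outweighs the two negative ones. For $m\ge 4$ the ratio $W_m(i)/Q(i)$ increases with $i$. Hence $\bE_m[i]\ge\mu$ by Chebyshev's sum inequality, which proves the second claim.

For the first, note that $W_4(i)=Q(i)(i+3d)$. Substituting in \eqref{eq:R} gives
\[
r_4=\frac{53d^2-2}{54d^2-6}\cdot\frac{3d+\mu}{4d-1}
\ge\left(1-\delta\,\frac{d(d+2)}{54d^2-6}\right)\left(1-\delta\,\frac{0.19\,d}{4d-1}\right).
\]
For $d\ge 3$ the two coefficients of $\delta$ are at most $1/32$ and $0.57/11$. Their sum is less than $1/12$.
\end{proof}

\subsection{Growth}

Define
\[
a_m=\frac{0.31}{m+\frac12},\qquad b_m=\frac{0.19}{m},\qquad c_m=\frac1{(2m+1)^2},\qquad
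\gamma_m=a_m-b_m+\frac{c_m-a_mb_m}{3}.
\]
For all $m\ge 1$ we have $a_m>b_m$ and $c_m>a_mb_m$, so $\gamma_m>0$.

\begin{lemma}\label{lem:growth}
For $m\ge 4$ we have $r_{m+1}\ge(1+\gamma_m\delta)\,r_m$.
\end{lemma}

\begin{proof}
The quadratic polynomial in the numerator of \eqref{eq:ratio} is convex, and it increases for $i \ge 1$. By Jensen's inequality and Lemma~\ref{lem:initial}, its average is at least its value at $i=1+0.81(d-2)$. Since $1/d=(1-\delta)/2$, that value is
\[
d^2\left(m+\tfrac12+0.31\,\delta\right)\left(m-0.19\,\delta\right).
\]
The denominator in \eqref{eq:ratio} equals $d^2\big((m+\frac12)^2-\delta^2/4\big)$. Therefore
\[
\frac{r_{m+1}}{r_m}\ge\frac{Y}{1-c_m\delta^2},\qquad\text{where}\qquad Y=(1+a_m\delta)(1-b_m\delta).
\]
Now $Y\ge 1-c_m\delta^2$, so the right side is at least
\[
Y+c_m\delta^2=1+(a_m-b_m)\delta+(c_m-a_mb_m)\delta^2 .
\]
Finally, $\delta^2\ge\delta/3$.
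\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:estimate}]
It remains to treat $d\ge 3$ and $m\ge 2$. Part (2) says that $r_m>(1-2^{1-m})^2$.

For $m\ge 4$ put $\Gamma_m=\gamma_4+\cdots+\gamma_{m-1}$. Lemmas~\ref{lem:initial} and~\ref{lem:growth} give
\[
r_m\ge(1-\delta/12)(1+\Gamma_m\delta).
\]
The right side is a concave function of $\delta\in[0,1]$, with values $1$ and $\frac{11}{12}(1+\Gamma_m)$ at the endpoints. Hence $r_m\ge\min\{1,\frac{11}{12}(1+\Gamma_m)\}$, and $r_m>1$ as soon as $\frac{11}{12}(1+\Gamma_m)>1$. The numbers $\gamma_4,\dots,\gamma_9$ are respectively greater than
\[
0.024,\quad 0.020,\quad 0.017,\quad 0.015,\quad 0.013,\quad 0.012 .
\]
For $m\ge 10$ we get $\Gamma_m>0.1$, and so $r_m>1$. This proves (3), and (2) in this range.

Using $i\le d-1$ in \eqref{eq:ratio} gives $r_{m+1}/r_m\le(2m+1)/(2m)$. Hence $r_3\ge\frac67r_4$ and $r_2\ge\frac45r_3$. The remaining cases of (2) can now be read from the following table.
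\[
\begin{array}{c|cccccccc}
m&2&3&4&5&6&7&8&9\\ \hline
r_m\ge&0.62&0.78&0.91&0.93&0.95&0.972&0.986&0.998\\
(1-2^{1-m})^2\le&0.25&0.57&0.77&0.88&0.94&0.969&0.985&0.993
\end{array}\qedhere
\]
\end{proof}

\part{Algebraic Reinterpretation}\label{part:2}

\section{Preliminaries}

Extending the field changes neither $c$ nor the rank of a module, so from now on $\bk$ is algebraically closed. We write $h^i$ for the dimension of $\rH^i$.

\subsection{Matrix factorizations}\label{ss:MF}

By \cite{eisenbud}, a nonzero graded maximal Cohen--Macaulay $R$-module $M$ without free summands is the cokernel of $A$ for a graded matrix factorization $(A,B)$ of $f$ that is \defi{reduced}, meaning that all entries lie in $\fm=(x_1,\dots,x_r)$. If $N$ is its size, then $\det A$ is a nonzero scalar multiple of $f^{\rank M}$. Thus
\begin{equation}\label{eq:size}
N\le d\cdot\rank M,
\end{equation}
with equality when $A$ is linear.

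Let $1 \le t\le c$. A general linear subspace $\bP^t\subset\bP^{r-1}$ avoids the singular locus of the hypersurface defined by $f$. By Bertini's theorem, it meets the hypersurface in a smooth hypersurface of $\bP^t$. Restricting $A$ and $B$ gives a matrix factorization of the restricted form. It has the same size, and it is reduced or linear if $(A,B)$ is.

\subsection{Supernatural bundles}

We use the following construction from \cite{ES}.

\begin{lemma}\label{lem:super}
Given integers $z_1,\dots,z_n$, there is a vector bundle $\cG$ on $\bP^n$ such that, for every $x\in\bZ$,
\[
\chi(\cG(x))=\prod_{j=1}^n(x+z_j)
\]
and $\cG(x)$ has cohomology in at most one degree. If all $x+z_j$ are nonnegative, then $\cG(x)$ has no higher cohomology.
\end{lemma}

\begin{proof}
Multiplication of $n$ binary linear forms is a finite flat map $\phi\colon(\bP^1)^n\to\bP^n$ with $\phi^*\cO(1)=\cO(1,\dots,1)$. Take $\cG=\phi_*\cO(z_1-1,\dots,z_n-1)$ and apply the K\"unneth formula.
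\end{proof}

\section{Ulrich Modules}

\subsection{Setup}

Let $n=2m-1$, and let $X\subset\bP^{n+1}$ be a smooth hypersurface defined by a form $f$ of degree $d\ge 2$. Let $(A,B)$ be a linear matrix factorization of $f$ of size $N$, and let $\cE$ be the sheaf associated with $\coker A$. Since $X$ is smooth, $\cE$ is a vector bundle on $X$. Its rank is $N/d$. By \cite{eisenbud}, the two-sided periodic complex
\begin{equation}\label{eq:periodic}
\cdots\xrightarrow{\,B\,}\cO_X(-d-1)^N\xrightarrow{\,A\,}\cO_X(-d)^N\xrightarrow{\,B\,}\cO_X(-1)^N\xrightarrow{\,A\,}\cO_X^N\xrightarrow{\,B\,}\cdots
\end{equation}
is exact, and so is its dual. In particular, $\cE$ has a resolution whose $j$th term is $\cO_X(-d_j)^N$. Dualizing \eqref{eq:periodic} also shows that $\cE^*(d-1)$ is the sheaf associated with the cokernel of the transpose $A^T$.

Let $\pi\colon X\to\bP^n$ be the projection from a point $p\notin X$. It is finite and flat, and $\pi^*\cO(1)=\cO_X(1)$. The matrix $A(p)$ is invertible, so $\coker A^T$ is a free module over the coordinate ring of $\bP^n$, with $N$ generators in degree $0$. Hence
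\begin{equation}\label{eq:push}
\pi_*\cE^*\cong\cO(1-d)^N,\qquad \pi_*\cO_X\cong\bigoplus_{i=0}^{d-1}\cO(-i).
\end{equation}

\subsection{Statement and Examples}

\begin{theorem}\label{thm:square}
With this notation, $(\rank\cE)^2\ge R(m,d)$.
\end{theorem}

Before the proof, we deduce the main theorem and test the bound on examples.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $m=e+1$, so that $2m\le c$. As in \S\ref{ss:MF}, restrict $(A,B)$ to a general $\bP^{2m}$. The resulting bundle has rank $N/d=\rank M$. By Theorem~\ref{thm:square} and Proposition~\ref{prop:estimate}(2), this integer is greater than $2^{e}-1$. This gives the bounds on rank and size. Rigidity follows from Proposition~\ref{prop:estimate}(3).
\end{proof}

\begin{example}\label{ex:quadric}
Clifford multiplication on the spin module of a smooth quadric of dimension $2m-1$ is a linear matrix factorization of size $2^m$. Its cokernel has rank $2^{m-1}$. Since $R(m,2)=4^{m-1}$, equality holds in Theorem~\ref{thm:square}.
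\end{example}

\begin{example}
A general skew-symmetric $2d\times 2d$ matrix of linear forms in five variables presents a bundle of rank $2$ on the smooth threefold defined by its Pfaffian. So for $e=1$, Theorem~\ref{thm:main} is sharp in every degree, and some lower bound on $e$ is needed for rigidity. When $d=3$, the proof below compares a space of dimension $40$ with a subspace of dimension $38$. This matches $R(2,3)=19/5$.
\end{example}

\subsection{The Euler characteristic}

\begin{lemma}\label{lem:euler}
For every vector bundle $\cG$ on $\bP^n$ and every $x\in\bZ$,
\[
\sum_{i=0}^{d-1}\chi\big(\cEnd(\cE)\otimes\pi^*\cG(x+i)\big)=N^2\,\chi(\cG(x)).
\]
\end{lemma}

\begin{proof}
Both sides are additive in $\cG$, and line bundles generate the Grothendieck group of $\bP^n$. So we may assume $\cG=\cO$. Consider the polynomials
\[
u(x)=\chi(\cEnd(\cE)(x)),\qquad v(x)=\binom{x+n}{n},\qquad \Delta(x)=\sum_{i=0}^{d-1}u(x+i)-N^2v(x).
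\]
We must show that $\Delta=0$.

By \eqref{eq:periodic} there is an exact sequence
\[
0\to\cE(-d)\to\cO_X(-1)^N\to\cO_X^N\to\cE\to 0 .
\]
Tensor it with $\cE^*(x+d-1)$ and use \eqref{eq:push}. The result is
\[
u(x+d-1)-u(x-1)=N^2\big(v(x)-v(x-1)\big).
\]
This says that $\Delta(x)=\Delta(x-1)$, so $\Delta$ is constant.

The bundle $\cEnd(\cE)$ is self-dual, the canonical bundle of $X$ is $\cO_X(d-n-2)$, and $n$ is odd. Serre duality therefore gives $u(d-n-2-x)=-u(x)$. Likewise $v(-n-1-x)=-v(x)$. Hence
\[
\Delta(-n-1-x)=-\sum_{i=0}^{d-1}u(x+d-1-i)+N^2v(x)=-\Delta(x),
\]
and the constant is zero.
\end{proof}

\subsection{Vanishing}

Now let $\cG$ be the bundle given by Lemma~\ref{lem:super} for the $n$ integers $d-1+d_j$ with $0\le j\le n-1$. Then
\begin{equation}\label{eq:chiG}
\chi(\cG(x))=W_m(x+d-1).
\end{equation}

\begin{lemma}\label{lem:vanish}
We have $\rH^i(X,\cEnd(\cE)\otimes\pi^*\cG)=0$ for all $i>0$.
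\end{lemma}

\begin{proof}
Let $0\le j\le n-1$. By \eqref{eq:push} and the projection formula,
\[
\pi_*\big(\cE^*(-d_j)\otimes\pi^*\cG\big)\cong\cG(1-d-d_j)^N .
\]
This bundle has Euler characteristic $0$ and has cohomology in at most one degree, so it has no cohomology at all. Let $\mathcal{K}$ be the $n$th syzygy bundle in the resolution of $\cE$, and tensor the resolution with $\cE^*\otimes\pi^*\cG$. We have just seen that its first $n$ terms then have no cohomology. Therefore
\[
\rH^i(X,\cE\otimes\cE^*\otimes\pi^*\cG)\cong\rH^{i+n}(X,\mathcal{K}\otimes\cE^*\otimes\pi^*\cG).
\]
The right side is zero for $i>0$, because $\dim X=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Let $P(y)=\chi(\cEnd(\cE)\otimes\pi^*\cG(y))$, a polynomial in $y$. By Lemma~\ref{lem:euler} with $x=y-d+1$ and by \eqref{eq:chiG},
\[
\sum_{i=0}^{d-1}P(y-i)=N^2\,W_m(y).
\]
So $P(0)=N^2\Lambda(W_m)$ by the definition \eqref{eq:Lambda} of $\Lambda$. Together with Lemma~\ref{lem:vanish}, this gives
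\[
h^0(\cEnd(\cE)\otimes\pi^*\cG)=N^2\,\Lambda(W_m).
\]
The identity of $\cE$ embeds $\pi^*\cG$ in $\cEnd(\cE)\otimes\pi^*\cG$. By \eqref{eq:push} and Lemma~\ref{lem:super},
\[
h^0(\pi^*\cG)=\sum_{i=0}^{d-1}h^0(\cG(-i))=\sum_{i=0}^{d-1}W_m(d-1-i)=\sum_{i=1}^{d-1}W_m(i).
\]
Thus $N^2\Lambda(W_m)\ge\sum_{i=1}^{d-1}W_m(i)$. As $N=d\cdot\rank\cE$, this is the claim.
\end{proof}

\begin{remark}
In characteristic $0$, Bott's theorem provides a twist of a Schur functor of the tangent bundle of $\bP^n$ whose cohomology table is proportional to that of $\cG$. It serves equally well in the proof, since the final inequality is unchanged by rescaling.
\end{remark}

\section{Arbitrary Graded Modules}

For a general module the resolution is not pure, and no choice of roots gives the vanishing in Lemma~\ref{lem:vanish}. We replace it with an inequality, which again comes from the identity endomorphism.

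\subsection{Setup}

Assume that $f$ defines a smooth hypersurface in $\bP^{r-1}$, and let $(A,B)$ be a reduced graded matrix factorization of size $N\ge 1$. Write $A\colon F_1\to F_0$ and $B\colon F_0(-d)\to F_1$, and extend periodically by $F_{i+2}=F_i(-d)$. The maps $A$ and $B$ assemble into maps $D\colon F_i\to F_{i-1}$.

Let $C_j$ be the module of $2$-periodic families of $S$-linear maps $F_i\to F_{i+j}$. It is graded and free of rank $2N^2$. Composition and the graded commutator $\partial=[D,-]$ make $C=\bigoplus_jC_j$ a differential graded algebra, and $\partial C\subseteq\fm C$. Fix a homogeneous basis of each $C_j$, and call the degree of a basis element its \defi{weight}. The image of a basis element under $\partial$ involves only basis elements of smaller weight.

\begin{lemma}\label{lem:general}
There are integers $n_1,\dots,n_{rd}\ge 0$ with $\sum_w n_w\le 2rN^2$ such that
\[
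|g(0)|\le\sum_{w=1}^{rd}n_w\,|g(w)|
\]
for every polynomial $g$ of degree $r-1$ whose roots are all real and at least $1$.
\end{lemma}

\begin{proof}
The element $f\cdot 1\in C_0$ is the boundary of the family given by $B$ on the even terms and by $0$ on the odd ones. Differentiating $AB=BA=f\cdot I$ shows that each $(\partial f/\partial x_i)\cdot 1$ is a boundary too. By smoothness, $f$ and its partial derivatives generate an $\fm$-primary ideal, which therefore contains a system of parameters $y_1,\dots,y_r$ of degree $d$. Choose $\sigma_i\in C_1$ of degree $d$ with $\partial\sigma_i=y_i\cdot 1$. Let $K$ be the Koszul complex on $y_1,\dots,y_r$. By the Leibniz rule, the assignment
\[
e_{i_1}\wedge\cdots\wedge e_{i_j}\mapsto\sigma_{i_1}\cdots\sigma_{i_j}\qquad(i_1<\cdots<i_j)
\]
is a map of graded complexes $K\to C$ that sends $1$ to $1$.

This map lands in the subcomplex spanned by the basis elements of weight at most $rd$. Inside it, the basis elements of the $C_j$ that have either $j<0$ or weight less than $j$ span a smaller subcomplex. Let $\overline C$ be the quotient. It is a bounded free complex in nonnegative homological degrees, and the weights of $\overline C_j$ lie between $j$ and $rd$. The identity has degree $0$ and does not lie in $\fm C_0$, so $K_0\to\overline C_0$ is split injective. Let $n_w$ be the number of basis elements of weight $w$ in $\overline C_1\oplus\cdots\oplus\overline C_r$.

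Let $z_1,\dots,z_{r-1}$ be positive integers, and let $\cG$ be the corresponding bundle on $\bP^{r-1}$ from Lemma~\ref{lem:super}. Sheafify the complexes. Since $K\otimes\cG$ is exact, the composite
\[
\rH^0(\cG)=\rH^0(K_0\otimes\cG)\to\rH^0(\overline C_0\otimes\cG)\to\bH^0(\overline C\otimes\cG)
\]
is zero. The first map is injective. The kernel of the second is a quotient of $\bH^{-1}(\overline C_{\ge1}\otimes\cG)$, so its dimension is at most $\sum_{j=1}^r h^{j-1}(\overline C_j\otimes\cG)$. Hence
\[
\prod_{i=1}^{r-1}z_i\le\sum_{w=1}^{rd}n_w\prod_{i=1}^{r-1}|z_i-w| .
\]
As functions of any one $z_i$, both sides are affine between consecutive integers. So the inequality holds for all real $z_i\ge 1$.
\end{proof}

\subsection{The exponential bound}

The polynomial used below is a standard one from the theory of approximate inclusion--exclusion; see \cite{KLS}.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
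Removing free summands does not increase the rank. By \S\ref{ss:MF} and \eqref{eq:size}, it is enough to bound $N$ from below when $f$ defines a smooth hypersurface and $r=c+1$. Choose $0<\eta<1$ so small that
\[
\theta=2(1-\eta)\sqrt{\eta/d}-\eta\big(1+\log(d/\eta)\big)>0 .
\]
For large $r$ put $t=\lceil\eta r\rceil$, $s=r-1-t$, and $L=rd$. With $T_s$ the Chebyshev polynomial of degree $s$, let
\[
g(w)=\prod_{j=1}^{t}\left(1-\frac wj\right)\cdot T_s\!\left(\frac{L+t-2w}{L-t}\right).
\]
This polynomial has degree $r-1$, and all its roots lie in $[1,L]$. It vanishes at $1,\dots,t$. For integers $t<w\le L$ we have
\[
|g(w)|\le\binom{L}{t}\le\exp\big(t+t\log(L/t)\big).
\]
On the other hand,
\[
g(0)\ge\frac12\left(\frac{\sqrt L+\sqrt t}{\sqrt L-\sqrt t}\right)^{s}\ge\frac12\exp\big(2s\sqrt{t/L}\big).
\]
Lemma~\ref{lem:general} now gives $2rN^2\ge\exp(\theta r-o(r))$, where the error term depends only on $d$ and $r$. So any $\beta$ with $1<\beta<\exp(\theta/2)$ has the required property.
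\end{proof}

\end{document}
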